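\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\H{\mathbb{H}}
\def\S{\mathbb{S}}
\def\Nil{{\rm Nil}_3}
\def\vt{\vartheta}
\def\ep{\varepsilon}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cZ{\mathcal{Z}}
\def\m{\mathfrak{m}}
\def\div{\mathop{\rm div}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem{defi}{Definition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lem}[defi]{Lemma}
\newenvironment{proof}{\rm\trivlist\item[\hskip\labelsep{\it Proof}:]}{\par\nopagebreak\hfill$\Box$\endtrivlist}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
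\rule{14cm}{1.5pt}\vspace{0.5cm}

{\Large\bf Embedded constant mean curvature surfaces}\\[0.3cm]
{\Large\bf of finite topology in Heisenberg space}\\[0.3cm]
\rule{14cm}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We extend to the Heisenberg space $\Nil(\tau)$ the structure theory of Meeks for properly embedded surfaces of constant mean curvature $H$ and finite topology, assuming that $H\geq\tau/\sqrt5$ and that the curvature is bounded. Such a surface cannot have exactly one end, and it has linear area growth. Each of its ends either lies in a vertical half-cylinder or projects properly into a half-strip, as dictated by a flux that never vanishes. If it has no ends, it is a rotational sphere. Since there are no reflections in $\Nil$, we replace the moving plane method by a sharp, localizable inequality between volume and area for mean convex domains.
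\end{abstract}

\section{Introduction}

The global theory of embedded surfaces of constant mean curvature (CMC) $H>0$ in $\R^3$ rests on three theorems. Alexandrov \cite{Ale} proved that the compact ones are round spheres. Meeks \cite{Mee} proved that a properly embedded one of finite topology cannot have exactly one end, and that its ends are cylindrically bounded. Korevaar, Kusner and Solomon \cite{KKS} then showed that each end converges to a Delaunay surface, and in particular carries nonzero flux. There are versions of these results in $\H^3$ \cite{KKMS}, and of the one-end theorem in $\H^2\times\R$ \cite{NeRo,EGR}. All of these proofs use reflections in planes.

The Heisenberg space $\Nil=\Nil(\tau)$, $\tau>0$, has no orientation reversing isometries, and its theory has developed along other lines. Abresch and Rosenberg \cite{AbRo} classified its CMC spheres by means of a holomorphic quadratic differential. Fern\'andez and Mira \cite{FeMi1} traced this differential to a harmonic Gauss map for surfaces with $H=1/2$ in $\H^2\times\R$. Through the correspondence of Daniel \cite{Dan}, this led them to the classification of entire minimal graphs in $\Nil$ \cite{FeMi2}. Recently Espinar and Mira \cite{EsMi} proved that closed weakly stable CMC surfaces in $\Nil$ are rotational spheres.

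None of these methods sees embeddedness, and even the analogue of Alexandrov's theorem is listed as an open problem in \cite{FeMi3}. Its sub-Riemannian version for $C^2$ surfaces is due to Ritor\'e and Rosales \cite{RiRo}, while the corresponding statement in hemispheres of some Berger spheres is false \cite{LiMa}.

The aim of this paper is to develop the embedded theory in $\Nil$ without reflections. Our main result is Theorem \ref{th:main}, which concerns properly embedded surfaces of finite topology and bounded second fundamental form with $H\geq\tau/\sqrt5$. It states that \emph{no such surface has exactly one end}, and that \emph{every end either lies in a vertical solid half-cylinder or projects properly into a half-strip of the base plane}. Moreover, \emph{the surface has linear area growth, and if it has two ends it lies in a vertical solid cylinder or in a vertical slab}. Both kinds of ends occur among the invariant surfaces of \cite{Tom,FMP}. The case of no ends is Alexandrov's theorem for these values of $H$.

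We do not reach all $H>0$, and we do not remove the bound on the curvature in the non-compact case. Remark 1 shows where the restriction on $H$ enters.

Let us outline the proof. Montiel and Ros \cite{MoRo} derived Alexandrov's theorem by opposing the Heintze--Karcher inequality to the Minkowski formula; see also \cite{HLMG,Bre}. In $\Nil$ the dilations give the Minkowski formula $\int_\Sigma(3-\nu^2)=8H\,{\rm Vol}(\Omega)$, where $\nu$ is the angle function \cite[Section 2]{EsMi}. So we need an inequality with exactly this integrand.

In Section 3 we construct, on the ball bounded by the rotational CMC sphere, a foliation by spheres and a vector field $W$ of divergence one. The leaves are not CMC surfaces. They are chosen so that $W$ has normal component $(3-\nu^2)/(8H)$ on the boundary and depends monotonically on the normal of the leaves.

In Section 4 we transplant $W$ to an arbitrary mean convex domain, where it satisfies $\div W\geq1$. This gives a sharp volume inequality. It also gives a nonnegative measure, $\div W-1$, which has a definite mass in every large ball unless the surface is a sphere.

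In Section 5 we show that the mean convex side of a surface of finite topology has cross-sections of bounded diameter. This step holds for every $H>0$ and needs no curvature bound. Integrating the measure between two cross-sections then shows that each end moves at a linear rate in the direction of its flux.

\section{Setup}

By scaling we assume $\tau=1$. We regard $\Nil$ as $\C\times\R$ with
$$(w,z)(w',z')=(w+w',\,z+z'+\Im(\bar ww')),\qquad ds^2=|dw|^2+(dz-\Im(\bar w\,dw))^2 .$$
The identity element is $e$, and $w=re^{i\vt}$. Vectors and covectors will be written as $V=(V_h,V_3)\in\C\times\R$, by their components in the left invariant orthonormal frame $E_1,E_2,E_3=\xi=\partial_z$. These three fields are divergence free. The Killing fields are spanned by
$$\xi,\qquad K_v=(v,\,2\Im(\bar vw))\quad(v\in\C),\qquad J=(iw,-|w|^2).$$
The fields $K_v+c\,\xi$ are the right invariant ones. The right invariant components of a vector $V$ and of a covector $p$ at $(w,z)$ are
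$$V^R=(V_h,\,V_3-2\Im(\overline{V_h}\,w)),\qquad p^R=(p_h-2iwp_3,\,p_3),$$
so that $\la p,V\ra=\la p^R,V^R\ra$.

For a domain $\Omega$ with smooth boundary $\Sigma$, we denote by $N$ the outer unit normal and by $\nu=\la N,\xi\ra$ the angle function. The mean curvature is $\frac12\div N$. The dilation field $Z=(w,2z)$ satisfies
\begin{equation}\label{dil}
\div Z=4,\qquad \div_\Sigma Z=3-\nu^2 .
\end{equation}

\subsection*{Rotational surfaces}

Put $X=(1+r^2)/2$. Along a rotational surface define the \emph{slope} $t$ by $dX+t\,dz=0$, and let
$$\sigma=\sqrt{1+t^2},\qquad Y=X\sigma^2,\qquad R^2=r^2\sigma^2+t^2=2Y-1 .$$
Then
\begin{equation}\label{normal}
N=\frac{(w(1+it),\,t)}{R},\qquad g:=N^R=\frac{(w(1-it),\,t)}{R}\in\S^2 .
\end{equation}

Fix $H>0$ and put $R_1=1/H$, $\rho_1=(1+R_1^2)/2$. The rotational sphere $S$ of mean curvature $H$ centered at $e$ \cite{Tom} is given by
$$X=\rho_1/\sigma^2,\qquad z=\rho_1(\arctan t+t/\sigma^2),\qquad |t|\leq R_1 .$$
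On it $R=R_1$. We denote by $B$ the closed ball it bounds. By \eqref{normal}, both $N$ and $g$ are diffeomorphisms from $S$ onto $\S^2$. The induced metric of $S$ is
$$r^2(1+r^2)\left(\frac{d\nu^2}{(1-\nu^2)^2}+(d\vt-d\arctan t)^2\right),$$
so $g:S\to\S^2$ is conformal.

Given a point $x^*$ of a surface $\Sigma$, there is thus a unique $c=c(x^*)\in\Nil$ such that $cS$ passes through $x^*$ with the same normal as $\Sigma$. We let $q(x^*)$ be the second fundamental form of $\Sigma$ minus that of $cS$. Its trace is twice the difference of the mean curvatures. If $q$ vanishes on an open set, then $c$ is locally constant there, and that set is a piece of a translate of $S$.

\begin{lem}\label{lem:noball}
Let $\Omega$ be a domain whose boundary has mean curvature at least $H$. If $\overline\Omega$ contains a left translate of $B$, then it equals that translate.
\end{lem}
\begin{proof}
Move the ball by left translations until it first touches $\partial\Omega$, and apply the maximum principle.
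\end{proof}

\section{A vector field on the CMC ball}

Throughout this section $H\geq1/\sqrt5$, that is, $R_1\leq\sqrt5$.

\subsection*{The model foliation}

For $1/2<\rho<\rho_1$ consider the rotational surface with profile
\begin{equation}\label{zone}
X=\rho\,\sigma^{-4/3},\qquad z=tX+2\beta,\qquad\text{where}\quad \beta=\frac\rho6\int_0^t(1+u^2)^{-2/3}\,du .
\end{equation}
Put $h=X+tz=Y+2t\beta$ and $\eta=\beta/h$. With primes denoting derivatives in $t$,
\begin{equation}\label{der}
z'=\frac{4X}{3\sigma^2},\qquad X'=-tz',\qquad Y'=\frac{2tX}{3},\qquad \beta'=\frac X6,\qquad h'=z .
\end{equation}
In particular $t$ is the slope. The derivative of $t\sigma^{-1/3}$ is $\sigma^{-7/3}(1+2t^2/3)\geq\sigma^{-4/3}$. Therefore
\begin{equation}\label{beta}
0\leq\eta\leq\frac\beta Y\leq\frac t{6\sigma}\qquad(t\geq0).
\end{equation}

Let $T=T(\rho)>0$ be the first value of $t$ at which $r=0$ or $R=R_1$. We call the part $|t|\leq T$ the \emph{zone}. On it $|t|\leq R\leq R_1$, and $\nu=t/R$ has positive derivative.

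Let $\rho_*=\frac12(1+R_1^2)^{2/3}$. If $\rho\leq\rho_*$, the zone is a smooth sphere. If $\rho>\rho_*$, its boundary circles have the same radius and slope as the circles $t=\pm T$ of $S$. We then close it up in a $C^1$ way with vertical translates of the two \emph{caps} $\{\pm t\geq T\}$ of $S$.

Write $s=\log\rho$, and accordingly $s_0=\log\frac12$, $s_*$, $s_1$. Let $S_s$ be the resulting sphere, and $S_{s_1}=S$. Then $g:S_s\to\S^2$ is a homeomorphism, and a diffeomorphism on each piece. We denote its inverse by $k(s,g)$.

By homogeneity in $\rho$, we have $ds=(dX+t\,dz)/h$ on the zones. Suppose that the upper cap of $S_s$ is that of $S$ lowered by $\ell(s)$. Comparing the two descriptions of the circle $t=T$ gives $d\ell=-(h/T)\,ds$. Hence the spheres $S_s$ move strictly outwards, from $e$ to $S$, and they foliate ${\rm int}\,B\setminus\{e\}$. The function $f_0$ which equals $s$ on $S_s$ is locally $C^{1,1}$ there, and $p=df_0$ is
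\begin{equation}\label{pe}
p=\frac{(w(1+it),\,t)}{h}\quad\text{on the zone},\qquad p=\frac{T}{h(T)}\,\frac{N}{|\nu|}\quad\text{on the caps}.
\end{equation}
We write $p=(Pe^{i\omega},Q)$ with $P\geq0$.

\subsection*{The vector field}

Let $a=\frac38Y$ and $b=-\frac32\beta$. On the zone we define $W=(W_h,C)$ by
\begin{equation}\label{Wzone}
W_h=(a+ib)\,p_h,\qquad C=D-\beta,\qquad\text{where}\quad D=\frac t4+\frac34\,r^2\sigma^2\eta .
\end{equation}
Since $Y/h=1-2t\eta$ and $|p|=R/h$, this gives
\begin{equation}\label{WN}
\la W,N\ra=\frac{R(3-\nu^2)}8-\beta\nu .
\end{equation}
On each cap we freeze $a,b,\beta,h,\eta$ and $R=R_1$ at their values on its boundary circle. There we define $W$ by \eqref{WN} and
\begin{equation}\label{Wcap}
W_h=\frac{aR_1}{h}\,N_h+ib\,p_h .
\end{equation}
Thus on the upper cap, where $T/R_1\leq\nu\leq1$,
\begin{equation}\label{Ccap}
C=\frac34R_1T\eta\,\frac{1-\nu^2}{\nu}+\frac{R_1\nu}4-\beta .
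\end{equation}
The field $W$ is bounded and continuous. As a function of $(s,N)\in(s_0,s_1)\times\S^2$ it is piecewise smooth and locally Lipschitz. So we may write $W=\cW(f_0,df_0)$.

\begin{lem}\label{lem:div}
$\div W=1$.
\end{lem}
\begin{proof}
The volume form is $dX\,dz\,d\vt$. On the zones we must therefore check that $\Xi=W(X)\,dz-W(z)\,dX$ satisfies $d\Xi=dX\wedge dz$. We have
$$W(X)=\frac{3r^2}{8h}(h+2t\beta),\qquad W(z)=\frac t4-\beta+\frac{3r^2}{8h}(th-2\beta),$$
and hence
$$\Xi(\partial_t)=z'\Big(\frac{3Y}4-t\beta-\frac{3+t^2}8\Big),\qquad \Xi(\rho\partial_\rho)=4X\beta-\frac{tX}4-\frac{3\beta}2 .$$
The functions $X,Y,z,\beta$ are linear in $\rho$. So \eqref{der} gives $d\Xi(\rho\partial_\rho,\partial_t)=hz'=(dX\wedge dz)(\rho\partial_\rho,\partial_t)$.

On the upper caps $N$ depends only on $w$, and $\div N_h=2/R_1$, $\div(iN_h/\nu)=-2$. The frozen coefficients depend only on $s$. By \eqref{WN},
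$$\div W=\frac{2a}h-\frac{2bT}h-\frac Th\,\frac{d\beta}{ds}.$$
As $Y=\rho_1$ is constant at $t=T$, \eqref{der} yields $d\beta/ds=\beta-Y/(4T)$. So $\div W=(Y+2T\beta)/h=1$. The lower caps are symmetric.
\end{proof}

We record some identities on the zone. From \eqref{der} we get
$$\frac Xh=\frac{1-2t\eta}{\sigma^2},\quad \frac zh=\frac{t+2\eta}{\sigma^2},\quad \eta'=\frac{1-8t\eta-12\eta^2}{6\sigma^2},\quad (r^2\sigma^2)'=\frac{2t}3(r^2-2).$$
Setting $A=aP$, it follows that $Q'=X/h^2$, $aP^2=\frac38\sigma^4r^2Q'$ and
\begin{equation}\label{PA}
aPP'=-\Big(D+\frac{tR^2}4\Big)Q',\qquad PA'=-\Big(D+\frac{t^3}4\Big)Q',
\end{equation}
$$D'=\frac14-t\eta+\frac{r^2}8\,(1-4t\eta-12\eta^2).$$
Substituting these, the terms containing $\eta$ cancel in the following expression:
\begin{equation}\label{mu}
\begin{aligned}
\mu&:=A'P'+C'Q'-\frac{P^2b'^2}{4a}\\
&=\left(\frac{(t+3r^2\eta)(t+tr^2+3r^2\eta)}{6r^2}+D'-\frac X6-\frac{r^2}{24}\right)Q'=\frac{R^2}{6r^2}\,Q' .
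\end{aligned}
\end{equation}

By \eqref{beta} we have $D'\geq\frac14-\frac{t^2}6+\frac{r^2}8(1-t^2)$. Since $R^2\geq t^2(1+r^2)$ and $r^2\leq5/\sigma^2$, we conclude that
\begin{equation}\label{incr}
D+\frac{tR^2}4\quad\text{and}\quad D+\frac{t^3}4\quad\text{are strictly increasing in }t .
\end{equation}
In particular $P$ and $A$ decrease for $t\geq0$, and there $-dP/dQ=(D+tR^2/4)/A$ increases. On the caps $Q$ is constant. Hence \emph{$p(S_s)$ is the boundary of a rotationally symmetric convex body $\cK_s$}, which contains the origin in its interior. This boundary is smooth except along the two circles that bound the flat faces corresponding to the caps.

Let $\Pi:S_s\to S$ be the map $k(s,g)\mapsto k(s_1,g)$. For a covector $\alpha$ tangent to a smooth piece of $\partial\cK_s$, put
$$\cB(\alpha)=\la d_p\cW(\alpha),\alpha\ra .$$

\begin{lem}\label{lem:conf}
At each point of a smooth piece of $S_s$, $\cB(\alpha)$ is a positive multiple of the squared norm of $\alpha|_{TS_s}$ for the pullback by $\Pi$ of the metric of $S$.
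\end{lem}
\begin{proof}
Write $\alpha=dp(v)$ with $v$ tangent to $S_s$, so that $\cB(\alpha)=\la dW(v),dp(v)\ra$. Here $d$ acts on the components in the left invariant frame.

On a cap $\Pi$ is an isometry and $dp_3=0$. Thus $\la dW,dp\ra$ is a positive multiple of $\la dN,dp\ra=|p|\,|dN|^2$. As $\alpha|_{TS_s}=|p|\,dN(v)$, the claim follows.

On the zone $\omega=\vt+\arctan t$, and \eqref{mu} gives
$$\la dW,dp\ra=aP^2\Big(d\omega+\frac{b'}{2a}\,dt\Big)^2+\mu\,dt^2=\frac{3\sigma^4}{16h^2}\left(2Xr^2\Big(d\vt+\frac{dz}{2X}\Big)^2+\frac{R^2\,dz^2}{2Xr^2}\right).$$
The last bracket equals $|dw|^2+(dz+r^2d\vt)^2$, whose value on $v$ is $|v^R|^2$.

Now let $v'$ be another tangent vector. Extend $v$ as a right invariant field $K$, and $v'$ as a left invariant field $E$. These commute, so
$$\alpha(v')=KEf_0=EKf_0=|p^R|\,\la dg(v'),v^R\ra .$$
Hence $\alpha|_{TS_s}$ has norm $|p^R|\,|v^R|$ for the pullback by $g$ of the round metric. Since $g:S\to\S^2$ is conformal, we are done.
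\end{proof}

\subsection*{Monotonicity}

Lemma \ref{lem:conf} says that $\cW(s,\cdot)$ is infinitesimally monotone. We also need this property for distant points.

\begin{lem}\label{lem:mono}
For any two points of $S_s$ we have $\la W_1-W_2,\,p_1-p_2\ra\geq0$. The inequality is strict if $s>s_*$ and the points lie on opposite closed caps.
\end{lem}
\begin{proof}
\emph{Two points of the zone.} By continuity we may avoid the poles. Regard $a+ib$ and $\kappa=C/P^2$ as functions of $Q$, and denote $d/dQ$ by a dot. The map
$$(p_h,Q)\longmapsto\big((a+ib)\,p_h,\ \kappa\,|p_h|^2\big)$$
extends $\cW(s,\cdot)$ from the zone to a slab. Its derivative is positive semidefinite, and positive definite where $p_h\neq0$, provided that $4a\dot\kappa>|\dot a+i\dot b+2\kappa|^2$. By \eqref{PA} and \eqref{mu},
$$\begin{aligned}
P^4\big(4a\dot\kappa-|\dot a+i\dot b+2\kappa|^2\big)&=\frac{4aP^2\mu}{Q'^2}-\big(aP\dot P+P\dot A+2C\big)^2\\
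&=\frac{\sigma^4R^2}4-\Big(2\beta+\frac{t(R^2+t^2)}4\Big)^2 .
\end{aligned}$$
By symmetry and \eqref{beta}, it suffices to prove that
\begin{equation}\label{key}
\frac{t(1+R^2)}{6\sigma}+\frac{t(R^2+t^2)}4<\frac{\sigma^2R}2\qquad\text{for }0\leq t<R\leq\sqrt5 .
\end{equation}
The left side is convex in $R$. At $R=t$ the non-strict inequality holds because $\sigma\leq3$. At $R=\sqrt5$ we need
$$2\sqrt5\,(1+t^2)-5t-t^3-4t/\sigma>0 .$$
For $t\leq2$ we use $4t/\sigma\leq\sqrt2\,(1+t)$. The expression is then at least
$$3.05-6.42\,t+4.47\,t^2-t^3=(t-1.2)^2(2.07-t)+0.0692-0.012\,t>0 .$$
For $2\leq t\leq\sqrt5$ we use $t/\sigma<1$, which leaves a concave function that is positive at both endpoints.

This proves the lemma on the zone, with strict inequality between its two boundary circles when $s>s_*$. As $\dot\kappa>0$, we also get $C>0$ for $t>0$ off the poles.

\emph{An estimate on the caps.} Let the subscript $T$ denote values on the circle $t=T$. We claim that on the upper cap
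\begin{equation}\label{lambda}
C\geq\lambda\,C_T,\qquad\text{where }\lambda=P/P_T\in[0,1],
\end{equation}
and that $C>0$ at the pole. In this paragraph $\sigma^2=1+T^2$. We have $P=Q_T\sqrt{1-\nu^2}/\nu$. By \eqref{Ccap}, the derivative of $C/P$ with respect to $\nu$ has the sign of
$$\varphi(\nu)=\frac{R_1}4(1-3T\eta)\,\nu(1-\nu^2)+\frac{R_1\nu}4-\beta .$$
By \eqref{beta} we have $T\beta\leq Y$, and so $3T\eta\leq1$. Hence $\varphi$ is concave, and it is enough to check its sign at the endpoints.

First, $\beta\leq R_1\sqrt{1+R_1^2}/12<R_1/4$. So $\varphi(1)$, which is the value of $C$ at the pole, is positive. Second, by \eqref{beta},
$$\frac{\varphi(T/R_1)}T\geq\frac14(1-3T\eta)\Big(1-\frac{T^2}{R_1^2}\Big)+\frac14-\frac{1+R_1^2}{12\sigma}.$$
This is nonnegative if $1+R_1^2\leq3\sigma$. Otherwise $\sigma<2$, and we replace $3T\eta$ by its upper bound $T^2/(2\sigma)<1$. The resulting expression is concave in $R_1^2\in[T^2,5]$. It is positive at $R_1^2=T^2$, and at $R_1^2=5$ it equals
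$$\frac{T^2\big((\sigma-2)^2(\sigma+3)+2\big)}{40\,\sigma(\sigma+1)}>0 .$$
This proves the claim.

\emph{The remaining pairs.} Write $W_{j,h}=(a_j+ib_j)\,p_{j,h}$ and $A_j=a_jP_j$ also on the caps. The minimum of $\la W_1-W_2,p_1-p_2\ra$ over all rotations of one of the points is
$$\Delta=(A_1-A_2)(P_1-P_2)+(C_1-C_2)(Q_1-Q_2)-P_1P_2\,\Theta(a_1+a_2,\,b_1-b_2),$$
where $\Theta(u,v)=\sqrt{u^2+v^2}-u$ is nonincreasing in $u$. On the upper cap, \eqref{Wcap} shows that $b_j=b_T$, that $a_j\geq a_T$, and that $A_j\leq A_T$ increases with $P_j$. So $\Delta\geq0$ for two points on the same cap.

For points on opposite caps, \eqref{lambda} gives
$$\Delta\geq2Q_TC_T(\lambda_1+\lambda_2)-\lambda_1\lambda_2\,P_T^2\,\Theta(2a_T,2b_T).$$
The first case shows that $P_T^2\,\Theta(2a_T,2b_T)<4Q_TC_T$. So $\Delta>0$ unless both points are poles, and then $\Delta>0$ because $C>0$ at the upper pole.

Finally, let the first point be on the upper cap and the second on the zone. Then
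$$\Delta\geq(A_2-A_T)(P_2-\lambda P_T)+(\lambda C_T-C_2)(Q_T-Q_2)-\lambda P_TP_2\,\Theta(a_T+a_2,\,b_T-b_2).$$
The right side is affine in $\lambda$, and it is nonnegative at $\lambda=1$ by the first case. At $\lambda=0$ it is clearly nonnegative if $t_2\leq0$. If $t_2>0$, then \eqref{PA} and \eqref{incr} give
$$P_2(A_2-A_T)\geq\int_{t_2}^T\Big(D+\frac{t^3}4\Big)Q'\,dt\geq C_2\,(Q_T-Q_2),$$
as required.
\end{proof}

\noindent{\it Remark 1:} The foliation, the field $W$ and Lemmas \ref{lem:div} and \ref{lem:conf} make sense for every $H>0$. Lemma \ref{lem:mono} does not extend to small $H$. Indeed, for $T=1$ the number $\beta$ is a fixed multiple of $1+R_1^2$. So the value $C=R_1/4-\beta$ at the upper pole is negative when $R_1$ is large.

\section{Applications to mean convex domains}

In this section $H\geq1/\sqrt5$, and $\Omega\subset\Nil$ is a domain whose boundary $\Sigma$ is smooth, properly embedded and of mean curvature at least $H$. We assume that $\overline\Omega$ is not a translate of $B$.

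\subsection*{Transplanting the foliation}

Let $\cV_s=\{V:\la p,V\ra\leq1\text{ for all }p\in\cK_s\}$. An absolutely continuous curve $\gamma:[s,s_1]\to\Nil$ will be called \emph{admissible} if $\gamma'(u)\in\cV_u$ for almost every $u$. Let $\cA_s$ be the set of endpoints of the admissible curves with $\gamma(s)=e$.

The bodies $\cK_s$ are uniformly bounded, so all the $\cV_s$ contain a fixed ball. The diameter of $\cV_s$ is $O((s_1-s)^{-1/2})$ as $s\to s_1$. Hence the sets $\cA_s$ are compact, depend continuously on $s$, and decrease to $\cA_{s_1}=\{e\}$.

We say that an admissible curve is \emph{extremal} for a covector $\zeta\neq0$ if, for almost every $u$, $\gamma'(u)$ maximizes on $\cV_u$ the covector $p$ at $\gamma(u)$ with $p^R=\zeta$. By rotational symmetry $\gamma'_h$ is then parallel to $p_h$. So $|p_h|$ and $p_3$ are constant along $\gamma$. The maximizer is unique except for at most one value of $u$, and the horizontal part of $\gamma$ solves a linear equation. Thus an extremal is determined by $\zeta$ and its endpoint.

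The curves $u\mapsto k(u,g)$ are extremals for $g$. Indeed, let $F(s,\cdot)$ be the gauge of $\cK_s$, so that $F(f_0,df_0)=1$. On each smooth piece, $V=\partial_pF$ is the maximizer of $df_0$, and $Vf_0=1$. Differentiating along a right invariant field $K$ gives $V(Kf_0)=-(\partial_sF)\,Kf_0$. So $g$ is constant along $V$.

In particular,
$$y(k):=k^{-1}\,\Pi(k)\in\cA_s\qquad\text{for all }k\in S_s,$$
and the closure of $\bigcup_s\cA_s$ contains $B$. By Lemma \ref{lem:noball} we can therefore define
$$f(x)=\max\{s\in(s_0,s_1]:\ x\cA_s\not\subset\Omega\},\qquad x\in\Nil .$$
We have $\Omega=\{f<s_1\}$. Since the $\cV_s$ contain a fixed ball, $f$ is Lipschitz, with a constant that depends only on $H$.

\begin{lem}\label{lem:contact}
The function $f$ is locally semiconvex in $\Omega$. For each $x\in\Omega$ there is $x^*\in\Sigma$ such that, with $c=c(x^*)$,
$$c^{-1}x\in S_{f(x)},\qquad c^{-1}x^*=\Pi(c^{-1}x).$$
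If $f$ is differentiable at $x$, then $df=d(f_0\circ c^{-1})$ at $x$.
\end{lem}
\begin{proof}
Let $s=f(x)$. Then $x\cA_s\subset\overline\Omega$, and some admissible curve $\gamma$ joins $x$ to a point $x^*\in\Sigma$. Replace its velocity $V(u)$ by $V+\ep(\widetilde V-V)$, with $\widetilde V(u)\in\cV_u$. The normal displacement of the endpoint is, to first order,
$$\ep\int_s^{s_1}\la N^R(x^*),(\widetilde V-V)^R\ra\,du ,$$
and this cannot be positive. So $\gamma$ is extremal for $N^R(x^*)$. After a left translation we may assume that $c=e$. By uniqueness $\gamma(u)=k(u,g)$, which gives the two relations.

Let $d_\Sigma$ be the signed distance to the sheet of $\Sigma$ through $x^*$, positive on the outer side. Let $K$ be a right invariant field with $\la K,N\ra=1$ at $x^*$. If $k',k''$ are close to $x$ and lie on the same leaf, then $\exp(\ep K)\,k'y(k'')\in\Sigma$ for some $\ep=-(1+o(1))\,d_\Sigma(k'y(k''))$. By the definition of $f$,
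\begin{equation}\label{comp}
f(\exp(\ep K)\,k')\geq f_0(k').
\end{equation}
Take $k''=k'$. Then $k'y(k')$ lies on $S$, which is tangent to $\Sigma$, and so $\ep=O(|k'-x|^2)$. As $f$ is Lipschitz, we get $f(k')\geq f_0(k')-O(|k'-x|^2)$, with equality at $x$. The constant is locally uniform in $x$, and the lemma follows.
\end{proof}

\noindent{\it Remark 2:} The semiconvexity constant depends only on a bound for the curvature of $\Sigma$ and on a compact subinterval of $(s_0,s_1)$ containing the values of $f$.

\vspace{0.2cm}

By Lemma \ref{lem:contact}, $df\in\partial\cK_f$ almost everywhere in $\Omega$. So we can define a bounded vector field on $\Omega$ by
$$W=\cW(f,df).$$
Let $\cZ$ be the open set of pairs $(s,p)$ that correspond to points of a zone with $R<R_1$.

\begin{pro}\label{pro:meas}
The distribution $\m=\div W-1$ is a nonnegative Radon measure on $\Omega$. If $\Sigma$ has constant mean curvature $H$ and bounded curvature, then on the set where $(f,df)$ lies in a given compact subset of $\cZ$, the density of $\m$ is at least a positive constant times $|q(x^*)|^2$.
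\end{pro}
\begin{proof}
By semiconvexity $p=df$ is locally of bounded variation, and hence so is $W$. The singular part of $(E_ip_j)$ is a symmetric, positive semidefinite matrix of measures. We examine the three parts of $\div W=\sum E_iW_i$, using the chain rule and the locality of the diffuse derivative \cite[Theorem 3.96 and Proposition 3.92]{AFP}.

\emph{Jump part.} The difference $p^+-p^-$ of the traces is a positive multiple of the normal to the jump set, and $p^\pm\in\partial\cK_f$. So this part is nonnegative by Lemma \ref{lem:mono}.

\emph{Cantor part.} Split $\Omega$ according to the closed smooth piece of $\partial\cK_f$ that contains $p$. On each of these sets, the polar matrix of the Cantor part of $(E_ip_j)$ has the form $\sum\alpha_l\otimes\alpha_l$, with $\alpha_l$ tangent to that piece. Its contribution to $\div W$ is $\sum\cB(\alpha_l)\geq0$.

\emph{Absolutely continuous part.} The points $x$ for which $c^{-1}x$ is on the boundary of a cap lie in a locally Lipschitz image of $\Sigma$. So they form a null set. Let $x$ be any other point at which $f$ is twice differentiable, and assume that $c=e$. Let $\cH$ be the Hessian of $f-f_0$ at $x$.

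Both functions solve $F(f,df)=1$, so $\cH$ is a combination of terms $\alpha\otimes\alpha$ with $\alpha$ tangent to $\partial\cK_s$. By Lemmas \ref{lem:div} and \ref{lem:conf}, the density of $\m$ at $x$ is a positive multiple of the trace of $\cH|_{TS_s}$ for the metric pulled back by $\Pi$.

Take $k',k''\in S_s$ with first order displacements $u$ and $u+v$ from $x$. The displacement of $k'y(k'')$ from $x^*$ is $d\Pi(u)+Lv$, where $Lv=x\cdot dy(v)$. The vector $Lv$ is tangent to $S$. Indeed, $(d\Pi(v)-Lv)^R=v^R$ is orthogonal to $g(x)=g(x^*)$. The same holds at nearby points, so the distance from $k'y(k'')$ to $S$ is $O(|k'-k''|^2)$.

Put $\lambda=Kf(x)$, which is positive because $(df)^R$ is a positive multiple of $N^R(x^*)$. Expanding \eqref{comp} to second order, we obtain
\begin{equation}\label{hess}
\cH(u,u)\geq\lambda\,\Big(q\big(d\Pi(u)+Lv,\ d\Pi(u)+Lv\big)-C_0|v|^2\Big)
\end{equation}
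for some constant $C_0$. With $v=0$, the trace of $\cH|_{TS_s}$ is at least $\lambda\,{\rm tr}\,q\geq0$.

For the last statement, note that by \eqref{normal} the horizontal part of $y(k)$ is
$$g_h\left(\frac1{1/R_1-i\nu}-\frac1{1/R-i\nu}\right).$$
So on $\cZ$ there is a unit vector $v_0$ with $Lv_0\neq0$. Optimizing \eqref{hess} over the multiples $v$ of $v_0$ gives
$$\cH(u,u)\geq\lambda\,q(d\Pi(u),d\Pi(u))+c_0\,q(d\Pi(u),Lv_0)^2 ,$$
with $c_0>0$. Now $q$ is a traceless form on a plane, so $|q(\cdot,Lv_0)|$ is a fixed multiple of $|q|\,|Lv_0|$. Taking the trace finishes the proof.
\end{proof}

As $x$ approaches $\Sigma$ we have $f(x)\to s_1$, and $x^*$ approaches $x$. So $df/|df|$ tends to the normal of $\Sigma$, while $R\to R_1$ and $\beta\to0$. By \eqref{WN}, the normal trace of $W$ on $\Sigma$ is $(3-\nu^2)/(8H)$. Therefore, for every Lipschitz function $\chi\geq0$ with compact support in $\overline\Omega$,
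\begin{equation}\label{local}
\int_\Omega\chi\,d\m=\frac1{8H}\int_\Sigma\chi\,(3-\nu^2)-\int_\Omega\chi-\int_\Omega\la W,\nabla\chi\ra .
\end{equation}
Taking $\chi=1$, and using \eqref{dil} for the ball itself, we obtain:

\begin{teo}\label{th:ineq}
Let $\Omega\subset\Nil(\tau)$ be a bounded smooth domain whose boundary has mean curvature at least $H$, where $H\geq\tau/\sqrt5$. Then
$$8H\,{\rm Vol}(\Omega)\leq\int_{\partial\Omega}(3-\nu^2).$$
Equality holds for the ball bounded by the rotational sphere of mean curvature $H$.
\end{teo}

\subsection*{A lower bound for the measure}

From now on $\Sigma$ is connected and has constant mean curvature $H$, and $\Omega$ is its mean convex side. Distances in $\overline\Omega$ will be measured along curves in $\overline\Omega$.

Suppose that $\Sigma$ has bounded second fundamental form. Then the normal exponential map embeds a collar $\Sigma\times[0,\delta_0)$ into $\overline\Omega$, for some $\delta_0>0$ \cite{MeTi}. The reason is that two sheets enclosing a very thin part of $\Omega$ would violate the maximum principle in the limit. In particular, the area of $\Sigma$ in ambient balls of a given radius is uniformly bounded.

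\begin{pro}\label{pro:lower}
If $\Sigma$ has bounded second fundamental form and is not a translate of $S$, there are $L_1,\delta_1>0$ such that every ball of radius $L_1$ in $\overline\Omega$ has $\m$-measure at least $\delta_1$.
\end{pro}
\begin{proof}
We first observe that the area of $\{|q|<\ep\}$ in intrinsic unit disks of $\Sigma$ tends to zero uniformly as $\ep\to0$. Otherwise, some complete limit of translates of $\Sigma$ would have $q=0$ on a set of positive area. By analyticity that limit would be a translate of $S$. Then $\Sigma$ would be compact, and hence itself a translate of $S$.

Suppose that the proposition fails. Then there are translates $\Omega_j$ of $\Omega$, containing $e$ at distance at least $\delta_0/2$ from the boundary, such that the ball of radius $j$ about $e$ has $\m_j$-measure tending to zero. A subsequence of the functions $f_j$ converges locally uniformly to a function $f_\infty$ with $f_\infty(e)<s_1$.

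Let $U$ be the component of $\{f_\infty<s_1\}$ containing $e$, and let $U'=U\cap\{f_\infty>s_0\}$. The set $U'$ is not empty. For otherwise $U=\Nil$, against Lemma \ref{lem:noball}. By Remark 2, $f_\infty$ is locally semiconvex on $U'$, and $df_j\to df_\infty$ almost everywhere on it. Thus $W_\infty=\cW(f_\infty,df_\infty)$ satisfies $\div W_\infty=1$ on $U'$.

Fix compact subsets of $U'$ and of $\cZ$. Consider the points $x$ of the first one at which $(f_j,df_j)$ lies in the second one. Those with $|q(x^*)|\geq\ep$ have volume tending to zero, by Proposition \ref{pro:meas}. Those with $|q(x^*)|<\ep$ have volume that is uniformly small with $\ep$. This follows from the first paragraph and the area bound, because $x$ is a uniformly Lipschitz function of $x^*$ and $f_j(x)$.

Hence $(f_\infty,df_\infty)\notin\cZ$ almost everywhere on $U'$. It follows that $f_\infty\geq s_*$ on $U'$, so $U'=U$. Moreover, $df_\infty$ lies almost everywhere on one of the two flat faces, that is,
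$$\partial_zf_\infty=\pm Q_T(f_\infty).$$

The measure $\div W_\infty$ has no jump part. By the strict inequality in Lemma \ref{lem:mono}, the sign above is a function of locally bounded variation with no jumps. So it is constant on $U$. Follow the vertical line through $e$ in the direction in which $f_\infty$ decreases. This half-line never leaves $U$, and along it $f_\infty$ decreases at a rate bounded away from zero. This contradicts $f_\infty\geq s_*$.
\end{proof}

\subsection*{Flux and compact surfaces}

Let $\chi$ be a Lipschitz function on $\overline\Omega$ whose gradient has compact support. For a vector field $V$, define
$$\Phi_\chi(V)=\int_\Sigma\la V,\nabla^\Sigma\chi\ra-2H\int_\Omega\la V,\nabla\chi\ra .$$
If $\chi$ itself has compact support, then $\int_\Sigma\div_\Sigma(\chi V)=2H\int_\Omega\div(\chi V)$. In that case $\Phi_\chi$ vanishes on Killing fields. If moreover $\chi\geq0$, then \eqref{dil} and \eqref{local} give
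\begin{equation}\label{virial}
8H\int_\Omega\chi\,d\m=-\Phi_\chi(Z)-8H\int_\Omega\la W,\nabla\chi\ra .
\end{equation}
Here $Z$ can be replaced by its left translate $Z_o$ centered at any point $o=(w_0,z_0)$, because
\begin{equation}\label{Zo}
Z-Z_o=K_{w_0}+2z_0\,\xi .
\end{equation}

\begin{cor}\label{cor:alex}
A compact connected embedded surface in $\Nil(\tau)$ with constant mean curvature $H\geq\tau/\sqrt5$ is a rotational sphere.
\end{cor}
\begin{proof}
The mean convex side is the bounded one, by Lemma \ref{lem:noball}. If the surface is not a translate of $S$, then \eqref{virial} with $\chi=1$ gives $\m=0$. This contradicts Proposition \ref{pro:lower}.
\end{proof}

\section{Properly embedded surfaces of finite topology}

Let $\Sigma\subset\Nil$ be a connected, non-compact, properly embedded surface of constant mean curvature $H>0$, and let $\Omega$ be its mean convex side. The next two results hold for every $H>0$ and need no bound on the curvature.

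\begin{lem}\label{lem:fill}
There is $L_0=L_0(H)$ with the following property. Every integral $1$-cycle $\Gamma$ in $\Omega$ that bounds in $\overline\Omega$ also bounds in its $L_0$-neighborhood in $\overline\Omega$.
\end{lem}
\begin{proof}
As $\Sigma$ is strictly mean convex, $\Gamma$ bounds a compactly supported integral current of least area in $\overline\Omega$. Away from $\Gamma$, its support is an oriented stable minimal surface $M\subset\Omega$. By \cite{Sch}, the curvature of $M$ is bounded by a universal constant at intrinsic distance at least $1$ from $\Gamma$.

There is $\delta=\delta(H)>0$ with the following property: if an intrinsic unit disk of a minimal surface with this curvature bound lies in $\Omega$, then so does the ambient ball of radius $\delta$ about its center. To see this, deform the disk normally, in both directions, by small multiples of a fixed bump function. The deformed disks have mean curvature less than $H$ in absolute value. So they cannot have a first contact with $\Sigma$.

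Suppose that some point of $M$, which we may take to be $e$, is at intrinsic distance more than $L_0$ from $\Gamma$. Let $M(j)\subset M$ be the intrinsic disk of radius $j$ about $e$. Choose an integer $n\geq2R_1/\delta$.

Apply the above property repeatedly to vertical translates of $M$. Each step gains height $\delta/2$ and loses one unit of radius. We get $(0,u)M(n)\subset\Omega$ for all $|u|\leq u_0$, where $u_0\to\infty$ as $L_0\to\infty$.

Next let $|v|,|v'|\leq R_1$ with $|v-v'|\leq\delta/2$, and let $x\in M(n)$. The point $(v',u)x$ is within distance $\delta/2$ of a point $(v,u')x$, with $|u-u'|\leq C_n$. So we can translate the whole family horizontally by $\delta/2$, losing one unit of radius and $C_n$ in height. After $n$ steps, $\Omega$ contains $\{|w|\leq R_1,\ |z|\leq u_0-nC_n\}$. For large $L_0$ this contradicts Lemma \ref{lem:noball}.
\end{proof}

Fix a point $o\in\Omega$ and let $d$ be the distance to $o$ in $\overline\Omega$. The following argument goes back to Gromov and Lawson \cite[Section 10]{GrLa}.

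\begin{pro}\label{pro:thin}
Assume that $\Sigma$ has finite topology. Then, for all large $\ell$, the frontier in $\overline\Omega$ of every component of $\{d>\ell\}$ has diameter at most $20L_0$.
\end{pro}
\begin{proof}
By the Mayer--Vietoris sequence of $\Nil\cong\R^3$, the group $H_1(\overline\Omega)$ is a quotient of $H_1(\Sigma)$. So it is generated by cycles in $\{d\leq\ell-4L_0\}$ when $\ell$ is large.

Suppose that two frontier points $x_1,x_2$ of a component are at distance more than $20L_0$. Join them to $o$ by shortest curves $\gamma_1,\gamma_2$, and join them to each other through the component. Adding a cycle in $\{d\leq\ell-4L_0\}$, we get a cycle $\Gamma$ that bounds in $\overline\Omega$. After an arbitrarily small perturbation, it lies in $\Omega$.

Consider the map $(d,{\rm dist}(\cdot,\gamma_1)):\overline\Omega\to\R^2$, whose components are $1$-Lipschitz. The points of $\gamma_2$ with $d\geq\ell-4L_0$ are at distance at least $4L_0$ from $\gamma_1$. So the image of $\Gamma$ stays outside the open square $(\ell-4L_0,\ell)\times(0,4L_0)$, up to the perturbation, and winds once around its center. On the other hand, the image of the filling given by Lemma \ref{lem:fill} misses that center. This is a contradiction.
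\end{proof}

We can now prove the main theorem. We call an end of $\Sigma$ \emph{vertical} if it is contained in a solid half-cylinder $\{|w|\leq c,\ \pm z\geq0\}$. We call it \emph{horizontal} if the projection $w$ maps it properly into a half-strip of $\C$.

\begin{teo}\label{th:main}
Let $\Sigma\subset\Nil(\tau)$ be a connected properly embedded surface with constant mean curvature $H\geq\tau/\sqrt5$, bounded second fundamental form and finite topology. Let $n$ be its number of ends. Then:
\begin{enumerate}
\item[{\rm (i)}] If $n=0$, then $\Sigma$ is a rotational sphere.
\item[{\rm (ii)}] $n\neq1$.
\item[{\rm (iii)}] Every end of $\Sigma$ is vertical or horizontal.
\item[{\rm (iv)}] If $n=2$, then either $\Sigma$ lies in a vertical solid cylinder and its ends go up and down, or $\Sigma$ lies between two parallel vertical planes and its ends are horizontal with opposite directions.
\item[{\rm (v)}] $\Sigma$ has at most linear intrinsic area growth. In particular, it is conformally a compact Riemann surface with $n$ punctures.
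\end{enumerate}
\end{teo}
\begin{proof}
Item (i) is Corollary \ref{cor:alex}, so assume $n\geq1$. In what follows $\ell$ is large, and all constants may depend on $\Sigma$ but not on $\ell$.

For a component $E$ of $\{d>\ell\}$, let $\chi_E$ be equal to $\min\{1,d-\ell\}$ on $E$ and to zero elsewhere. Choose a frontier point $o_E$ of $E$. By Proposition \ref{pro:thin}, $\nabla\chi_E$ is supported at bounded distance from $o_E$. Since $W$ is bounded and $\Sigma$ has uniform local area bounds,
\begin{equation}\label{cut}
\int_\Omega|\la W,\nabla\chi_E\ra|=O(1),\qquad \Phi_{\chi_E}(V)=O(1).
\end{equation}
The second estimate holds for the left translate $V$ to $o_E$ of any fixed smooth vector field.

\emph{The ends of $\overline\Omega$.} If $E$ is bounded, then \eqref{virial} with $Z_{o_E}$, together with \eqref{cut}, bounds $\int\chi_E\,d\m$. By Proposition \ref{pro:lower}, $d-\ell$ is then uniformly bounded on $E$.

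By Lemma \ref{lem:noball}, every point of $\Omega$ is at bounded distance from $\Sigma$. So each unbounded component of $\{d>\ell\}$ contains an end of $\Sigma$. Hence the number $n'$ of unbounded components is constant for $\ell\geq\ell_0$, and $1\leq n'\leq n$.

Fix one of the $n'$ nested families $E_\ell$ of unbounded components. Write $\chi_\ell=\chi_{E_\ell}$ and $o_{E_\ell}=(w_\ell,z_\ell)$. By the bound on the bounded components, every point $x\in E_{\ell_0}$ is at bounded distance from $o_{E_\ell}$, for some $\ell=d(x)+O(1)$. The local area bound now shows that $\Sigma\cap\{d\leq\ell\}$ has area $O(\ell)$. This gives the area growth in (v). It implies that the annular ends of $\Sigma$ are parabolic, which proves (v).

\emph{The flux of an end.} The function $\chi=\chi_{\ell_0}-\chi_\ell$ is nonnegative and has compact support. So the restriction $\Phi$ of $\Phi_{\chi_\ell}$ to Killing fields does not depend on $\ell$. Define $\phi\in\R$ and $\mathcal P\in\C$ by
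$$\Phi(\xi)=\phi,\qquad \Phi(K_v)=\Re(\bar v\,\mathcal P).$$
By Proposition \ref{pro:lower}, $\int\chi\,d\m$ grows at least linearly in $\ell$. By \eqref{virial}, \eqref{Zo} and \eqref{cut} we conclude that
\begin{equation}\label{drift}
\Re(\bar w_\ell\,\mathcal P)+2\phi\,z_\ell=8H\int_\Omega\chi\,d\m+O(1)\geq c\,\ell-O(1)
\end{equation}
for some $c>0$. In particular,
$$(\mathcal P,\phi)\neq(0,0).$$

The left translates of $K_v$ and $J$ to the point $(w_\ell,z_\ell)$ are
$$K_v-2\Im(\bar vw_\ell)\,\xi\qquad\text{and}\qquad J-K_{iw_\ell}-|w_\ell|^2\xi .$$
So \eqref{cut} gives
\begin{equation}\label{conf}
\mathcal P+2i\phi\,w_\ell=O(1),\qquad \Im(\bar w_\ell\,\mathcal P)+\phi\,|w_\ell|^2=O(1).
\end{equation}
If $\phi\neq0$, the first relation shows that $w_\ell$ is bounded, and \eqref{drift} shows that $\phi\,z_\ell\to+\infty$. If $\phi=0$, then $\mathcal P\neq0$. The second relation then keeps $w_\ell$ at bounded distance from the line $\R\mathcal P$, and by \eqref{drift} it diverges in the direction of $\mathcal P$. Every end of $\Sigma$ lies in one of the sets $E_{\ell_0}$, so (iii) follows.

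\emph{Balancing.} The sum of the $n'$ functions $\chi_{\ell_0}$ equals $1$ outside a compact set. So the $n'$ fluxes add up to zero. As none of them vanishes, $n\geq n'\geq2$. This proves (ii). If $n=2$, then $n'=2$ and the two fluxes are opposite. Item (iv) now follows from the previous paragraph.
\end{proof}

Finite topology was used only to find cross-sections of bounded size. When these are given in advance, the topology can be arbitrary.

\begin{cor}
Let $H\geq\tau/\sqrt5$. No connected, non-compact, properly embedded surface in $\Nil(\tau)$ with constant mean curvature $H$ and bounded second fundamental form is contained in a vertical solid half-cylinder.
\end{cor}
\begin{proof}
Suppose that $\Sigma\subset\{|w|\leq c,\ z\geq0\}$. The downward case is symmetric. By Lemma \ref{lem:noball}, $\Omega$ lies in the same half-cylinder. Apply \eqref{virial} with $\chi=\min\{1,(\ell-z)_+\}$ and with $Z$ centered at $(0,\ell)$. The right side is bounded independently of $\ell$, so $\m(\Omega)<\infty$. This contradicts Proposition \ref{pro:lower}.
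\end{proof}

\end{document}
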